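# The Szemerédi–Petruska conjecture and the order of τ-critical hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $v(r,t)$ be the largest number of vertices of a $\tau$-critical $r$-uniform hypergraph with cover number $t$. We prove that $v(3,t)=\binom{t+2}{2}$ for every $t$, as conjectured by Szemerédi and Petruska in 1972, and we find all extremal hypergraphs. For $r\ge4$ and $t\ge t_0(r)$ we prove that $v(r,t)=\binom{t+r-2}{r-1}+t+r-2$, with a unique extremal hypergraph. This answers a question of Gyárfás, Lehel and Tuza for large $t$.

## 1. Introduction

A *hypergraph* $H$ is a finite family of nonempty finite sets, called edges. Its vertex set $V(H)$ is their union. A *cover* is a set meeting every edge, and $\tau(H)$ is the least size of a cover. We call $H$ *critical* if deleting any edge lowers $\tau$. Let $v(r,t)$ be the maximum of $|V(H)|$ over critical $r$-uniform $H$ with $\tau(H)=t$.

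Let $G^+$ be obtained from a hypergraph $G$ by adding a different new vertex to each edge. If $G$ is critical, then so is $G^+$, with the same cover number. Taking $G$ to be the complete $(r-1)$-uniform hypergraph on $t+r-2$ vertices gives a hypergraph $H_{r,t}=G^+$, which shows that
$$v(r,t)\ge L(r,t):=\binom{t+r-2}{r-1}+t+r-2 .$$

### Previous results

Erdős and Gallai [3] proved $v(2,t)=2t$. Szemerédi and Petruska [15] conjectured, in an equivalent form about maximum cliques, that $v(3,t)=L(3,t)=\binom{t+2}{2}$. They proved the upper bound $8t^2+3t$. Gyárfás, Lehel and Tuza [6] improved this to $2t^2+t$, and Tuza to $\frac34t^2+t+1$ (see [12]). The best asymptotic bound is due to Kézdy and Lehel [11]:
$$v(3,t)\le\binom{t+2}{2}+6t^{5/3}+3t^{4/3}+9t-3 .$$
Jobson, Kézdy and Lehel [9] verified the conjecture for $t\le4$. The extremal structure was conjectured to be unique for $t\ge4$ (see [11]).

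For general $r$, the bound $v(r,t)\le t^{r-1}+t\binom{t+r-2}{r-2}$ of [6] gives the order of magnitude, and Tuza [16, 17] obtained improved estimates. Gyárfás, Lehel and Tuza asked whether $v(r,t)=L(r,t)$ for $t\ge r$, or at least asymptotically ([6], [16, Problem 18], [12]). For fixed $r\ge4$, even the asymptotic question was open. Recently Iarovikova, Kupavskii, Liu, Lobatskii and Shubin [7] found the asymptotics in the opposite range, $t\le r+1$ with $r\to\infty$.

### New results

**Theorem 1.** For every $t\ge1$ we have $v(3,t)=\binom{t+2}{2}$. The extremal critical hypergraphs are $K_{t+1}^+$, together with $(2K_2)^+$ for $t=2$ and $C_5^+$ for $t=3$.

**Theorem 2.** For all $r\ge2$ and $t\ge1$,
$$v(r,t)\le\binom{t+r-1}{r-1}+t-1\le\Big(1+\frac{r-1}{t}\Big)L(r,t).$$

**Theorem 3.** For every $r\ge4$ there is $t_0(r)$ such that $v(r,t)=L(r,t)$ for all $t\ge t_0(r)$. For such $t$, the only extremal critical hypergraph is $H_{r,t}$.

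We do not determine the exact value when $r\ge4$ and $t<t_0(r)$.

To obtain the clique form, consider an $r$-uniform hypergraph on an $n$-element ground set with clique number $n-t$. The complements of its maximum cliques are the minimum covers of its hypergraph of non-edges. By Lemma 5(a) below, the maximum cliques have at least $n-v(r,t)$ common vertices. So if $r=3$ and they have no common vertex, then $n\le\binom{t+2}{2}$. This is the original conjecture.

### Method

Ishikawa, Ito and Okada [8, §2] evaluate a compound determinant by giving each column set a partner set. They choose the partners so that the Laplace pairing of minors is triangular along a filtration. A similar pairing appears here, along a filtration by minimum covers, in which each new vertex supplies one new diagonal entry.

The inequality that a triangular pairing yields (Lemma 4) is classical, and Kézdy and Lehel [11] also use it for this problem. The new ingredient is the construction of the pairs. Our vertex step is inspired by the degree bounds of Hajnal and Surányi for critical graphs (see [14, Chapter 12]).

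## 2. Preliminaries

We write $A+x$ for $A\cup\{x\}$ and $A-x$ for $A\setminus\{x\}$. The degree of a vertex $x$ is $d(x)$. A *leaf* is a vertex of degree one.

**Lemma 4** (Lovász [13], Frankl [4], Kalai [10]). Let $(A_i,B_i)$, $1\le i\le h$, be pairs of disjoint sets with $|A_i|=s$ and $|B_i|\le b$. If $B_i\cap A_j\neq\emptyset$ whenever $i<j$, then $h\le\binom{s+b}{s}$.

*Proof.* Pad each $B_i$ to size $b$ with new elements. Take a Vandermonde matrix $P$ with $s+b$ rows and one column for each element, so that all its maximal minors are nonzero. Laplace expansion gives
$$\det(P_{A_j}\,|\,P_{B_i})=\sum_{|I|=s}\pm\det P^{I}_{A_j}\,\det P^{\bar I}_{B_i},$$
where $I$ runs over sets of rows and the sign depends only on $I$. So the $h\times h$ matrix of these determinants has rank at most $\binom{s+b}{s}$. It is triangular with nonzero diagonal. ∎

Let $H$ be critical with $\tau(H)=t$. For each edge $e$ fix a *witness* $B_e$, that is, a set of $t-1$ vertices meeting all the other edges. Then $B_e\cap e=\emptyset$, and $B_e+u$ is a minimum cover for each $u\in e$. In particular, every vertex lies in a minimum cover, and no edge contains another.

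**Lemma 5.**

(a) If $H$ is $r$-uniform and $\tau(H)=t$, then the union of its minimum covers has at most $v(r,t)$ vertices.

(b) Let $H$ be critical, and let $w$ be a leaf in an edge $f$ with $|f|\ge2$. Replacing $f$ by $f-w$ gives a critical hypergraph with the same cover number. The degrees of the remaining vertices are unchanged.

*Proof.* (a) A minimal subfamily $H'$ with $\tau(H')=t$ is critical. Every minimum cover of $H$ is a minimum cover of $H'$, and so lies in $V(H')$.

(b) Every cover of the new hypergraph covers $H$. In any cover or witness of $H$ containing $w$, we may replace $w$ by a vertex of $f-w$. Finally, $f-w$ was not already an edge, since no edge contains another. ∎

## 3. Triangular systems from minimum covers

In this section $H$ has cover number $t$, and its edges have size at most $k+1$. Put
$$m_s=\binom{t-1+s}{s}.$$
Let $\mathcal F$ be a nonempty family of minimum covers, with union $U$. A *blocker* of $\mathcal F$ is a set meeting every member of $\mathcal F$.

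A *certificate* for $\mathcal F$ is a sequence of pairs $(A_i,B_i)$ of disjoint vertex sets, with $1\le|A_i|\le k$ and $|B_i|\le t-1$, such that:

* **(C1)** $B_i$ meets $A_j$ whenever $i<j$ and $|A_i|=|A_j|$.
* **(C2)** $B_i$ meets every blocker of $\mathcal F$ of size at most $|A_i|$.

The *level* of a pair $(A,B)$ is $|A|$. By (C1) and Lemma 4,
$$\text{there are at most } m_s \text{ pairs of level } s.\tag{1}$$

We always start with a single minimum cover and the empty certificate. We then enlarge $\mathcal F$ and append pairs, using the two steps below. Enlarging $\mathcal F$ preserves (C2) for the old pairs. If each appended set $A$ is a blocker of the old family, then (C2) gives (C1) between old and new pairs. A vertex is *new* in a step if it enters $U$ in that step.

**Lemma 6 (cover step).** Let $M$ be a minimum cover. Any certificate for $\mathcal F$ extends to a certificate for $\mathcal F\cup\{M\}$ by appending exactly $|M\setminus U|$ pairs. Each appended pair $(A,B)$ has the following properties:

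* $A$ is a blocker of $\mathcal F$ and $A\subseteq U\setminus M$;
* $B\supseteq M\cap U$;
* if $|A|=k$, then $A+y$ is an edge for some $y\in M\setminus U$.

*Proof.* Put $D=M\setminus U$ and $d=|D|$. Let $\Gamma$ consist of

1. all blockers of $\mathcal F$ that lie in $U\setminus M$ and have size at most $k-1$;
2. all sets $e\cap U$, where $e$ is an edge disjoint from $M\cap U$.

Every member of $\Gamma$ is a blocker of $\mathcal F$ contained in $U\setminus M$, and so is nonempty. An edge $e$ as in item 2 meets $D$. Hence $|e\cap U|\le k$, and equality forces $e=(e\cap U)+y$ with $y\in D$.

If $C$ covers $\Gamma$, then $(M\cap U)\cup C$ covers $H$. Therefore $\tau(\Gamma)\ge d$.

List $\Gamma$ in order of nondecreasing size. Each member raises the cover number of the initial segment by at most one. For $1\le i\le d$, let $A_i$ be the member at which this cover number first reaches $i$. Let $C_i$ be a set of size $i-1$ covering all members before $A_i$. Then $C_i\cap A_i=\emptyset$. Put
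$$B_i=(M\cap U)\cup C_i .$$
This set is disjoint from $A_i$ and has size at most $t-d+i-1\le t-1$. Append the pairs in the order $(A_d,B_d),\dots,(A_1,B_1)$. Since $C_i$ meets $A_j$ for $j<i$, condition (C1) holds.

For (C2), let $A$ be a blocker of $\mathcal F\cup\{M\}$ with $|A|\le|A_i|$. If $A$ meets $M\cap U$, then it meets $B_i$. Otherwise $A$ meets $D$. In that case $A\cap U$ is a blocker of $\mathcal F$ that lies in $U\setminus M$ and has size less than $|A_i|$. It therefore precedes $A_i$ in the list, and so it meets $C_i$. ∎

**Proof of Theorem 2.** Let $H$ be critical and $r$-uniform with $n$ vertices, and take $k=r-1$. Adding all minimum covers by cover steps gives a certificate with $n-t$ pairs. By (1),
$$n-t\le\sum_{s=1}^{r-1}\binom{t-1+s}{s}=\binom{t+r-1}{r-1}-1 .$$
The second inequality follows from $\binom{t+r-1}{r-1}=\frac{t+r-1}{t}\binom{t+r-2}{r-1}$. ∎

Criticality allows one new vertex to supply several pairs.

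**Lemma 7 (vertex step).** Let $H$ be critical, let $X$ be a vertex set disjoint from $U$, and let $y\in X$. Let $\mathcal E$ be a nonempty set of edges, each properly containing $X$. Suppose that $B_e+u\in\mathcal F$ for all $e\in\mathcal E$ and $u\in e\setminus X$.

For all $e\in\mathcal E$, add the cover $B_e+y$ to $\mathcal F$ and append the pair $(e\setminus X,B_e)$. The result is a certificate, and $y$ is the only new vertex.

*Proof.* The old covers avoid $X$, so each $e\setminus X$ is a blocker of the old family. For distinct $e,f\in\mathcal E$, the set $B_e$ meets $f$ and avoids $X$, so it meets $f\setminus X$. This proves (C1).

A blocker of the new family that misses $B_e$ must contain $(e\setminus X)+y$. It is then larger than $e\setminus X$, which proves (C2). Finally, each $B_e$ already lies in $U$. ∎

A *vertex step at $y$* means the case $X=\{y\}$.

## 4. Proof of Theorem 1

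**Lemma 8.** Let $r\ge2$. A critical $r$-uniform hypergraph $H$ with cover number $t$ and $v(r,t)$ vertices has a leaf.

*Proof.* Choose a vertex $y$ lying in as few minimum covers as possible. We claim that every vertex $x\ne y$ lies in a minimum cover avoiding $y$.

Suppose not. Then every minimum cover containing $x$ contains $y$, so by the choice of $y$ the two vertices lie in exactly the same minimum covers. Take an edge $e\ni x$ and a vertex $u\in e-x$. The cover $B_e+x$ shows that $y\in B_e$. But then $B_e+u$ contains $y$ and not $x$, a contradiction.

Now replace $y$, in each edge $e$ containing it, by a new vertex $y_e$. This does not lower $\tau$. The minimum covers avoiding $y$ remain covers, and each $B_e+y_e$ is a cover. So the new hypergraph has cover number $t$, and all its $v(r,t)-1+d(y)$ vertices lie in minimum covers. Lemma 5(a) gives $d(y)=1$. ∎

**Proposition 9.** Let $H$ be critical and 3-uniform, with $n$ vertices and cover number $t$. Let $\{x,z,w\}$ be an edge in which $w$ is a leaf and $d(x)\ge2$. Then
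$$n\le\binom{t+2}{2}+d(z)-d(x).$$
If equality holds, then every edge through $z$ contains a leaf.

*Proof.* There are at least two edges, so $t\ge2$. Delete $w$ using Lemma 5(b), and work in the resulting critical hypergraph, with $k=2$. It has $n-1$ vertices and contains the edge $e_0=\{x,z\}$. Let $B_0$ be the witness of $e_0$. Every cover contains $x$ or $z$, and so does the witness of every other edge.

We build a certificate in two stages.

*Stage 1.* Start with the cover $B_0+z$, and proceed as follows.

1. Add all minimum covers that contain $z$ and avoid $x$, by cover steps.
2. Make a vertex step at $x$, using the $d(x)-1$ edges $e\ne e_0$ through $x$. This is allowed: $z\in B_e$ for these edges, so the covers $B_e+u$ with $u\in e-x$ have already been added.
3. Add all remaining minimum covers containing $z$, by cover steps.
4. Add the cover $B_0+x$. It brings no new vertex and no pair.

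Let $U_1$ be the union of the covers so far. It contains $x$, $z$ and $B_0$.

*Stage 2.* Add all remaining minimum covers, by cover steps. They all contain $x$.

Every Stage 1 pair $(A,B)$ has $z\in B$. Every Stage 2 pair has $x\in B$, and hence $x\notin A$. Each vertex outside the first cover supplies one pair, except that $x$ supplies $d(x)-1$. So the number of pairs is
$$n-t+d(x)-3 .$$

Call a pair *bad* if $z\in A$. Bad pairs occur only in Stage 2. There $A$ meets $B_0+x$, so $A\ne\{z\}$. A bad pair therefore has level 2. By Lemma 6 it has a *source*: an edge $A+y$ through $z$, where $y$ is new in the step that produced the pair.

The source determines $A$, because $y$ enters $U$ strictly later than its other two vertices. By (C1), distinct pairs have distinct sets $A$. Since $e_0$ is not a source, there are at most $d(z)-1$ bad pairs.

Discard the bad pairs. Delete $z$ from every Stage 1 set $B$, and delete $x$ from every Stage 2 set $B$. Condition (C1) survives, because no remaining set $A$ contains $z$ and no Stage 2 set $A$ contains $x$. Now every $B$ has size at most $t-2$. Applying Lemma 4 at levels 1 and 2 gives
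$$n-t+d(x)-3-(d(z)-1)\le(t-1)+\binom t2 .$$
Since $\binom t2+2t+1=\binom{t+2}{2}$, this is the stated inequality.

*The case of equality.* If equality holds, then every edge $e\ne e_0$ through $z$ is a source, whatever the order of Stage 2. Such an edge has a vertex outside $U_1$, and it also meets $B_0$. So it has the form $e=\{z,u,y\}$ with $u\in U_1$ and $y\notin U_1$. We show that $y$ is a leaf. Suppose that $y$ lies in another edge $f$.

First suppose $z\in f$. Then $f-y\subseteq U_1$ as well. Begin Stage 2 with the cover $B_e+y$. Since $B_e+z$ was added in Stage 1, the only new vertex is $y$. This step produces one pair, and afterwards $e\cup f\subseteq U$. So $e$ and $f$ cannot both be sources, a contradiction.

Now suppose $z\notin f$. Since $y\notin U_1$, the cover $B_f+y$ avoids $z$, and so $x\in B_f$. Begin Stage 2 with the covers $B_f+u'$ for $u'\in f-y$. Then make a vertex step at $y$ with $\mathcal E=\{f\}$, and finish with cover steps. The vertex step produces the single pair $(f-y,B_f)$, which is not bad and has $x\in B_f$. So the count above still applies. But $y$ is not new in any cover step, so $e$ is not a source. The inequality is then strict, a contradiction. ∎

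We also use a theorem of Gyárfás and Lehel [5]: a critical graph $G$ with $\tau(G)=t$ satisfies $|V(G)|+|E(G)|\le\binom{t+2}{2}$, with equality exactly for $K_{t+1}$, $2K_2$ and $C_5$. It is needed only to list the extremal hypergraphs.

**Proof of Theorem 1.** We use induction on $t$. For $t=1$ the only critical hypergraph is a single edge, which is $K_2^+$. Let $t\ge2$, and let $H$ be critical and 3-uniform with cover number $t$ and $n=v(3,t)\ge\binom{t+2}{2}$ vertices.

Suppose $H$ is disconnected. Then it is a vertex-disjoint union of two critical hypergraphs with positive cover numbers $t_1+t_2=t$. By induction,
$$n\le\binom{t_1+2}{2}+\binom{t_2+2}{2}=\binom{t+2}{2}+1-t_1t_2 .$$
Hence $t_1=t_2=1$, $n=\binom{t+2}{2}$ and $H=(2K_2)^+$.

Suppose $H$ is connected. By Lemma 8 it has a leaf. Let $\{x,z,w\}$ be any edge with a leaf $w$, labelled so that $d(x)\ge d(z)$. Connectivity gives $d(x)\ge2$. Proposition 9 now gives $n=\binom{t+2}{2}$ and $d(x)=d(z)$.

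Equality therefore holds in Proposition 9 for both orderings of $x$ and $z$. So every edge through $x$ or $z$ contains a leaf, while $x$ and $z$ are not leaves. By connectivity, every edge of $H$ contains exactly one leaf. By Lemma 5(b), $H=G^+$ for a critical graph $G$ with $|V(G)|+|E(G)|=\binom{t+2}{2}$. The theorem of Gyárfás and Lehel completes the proof. ∎

## 5. Proof of Theorem 3

Fix $k=r-1\ge3$ and let $t$ be large. All implied constants depend only on $k$. Put $N=t+k-1$, so that
$$m_k=\binom Nk,\qquad m_{k-1}=\frac kN\,m_k,\qquad L(r,t)=m_k+N .$$

### 5.1 The pairing in polynomial form

To compare different levels, we use the polynomial form of the triangular pairing. Give each vertex $x$ a linear form $\ell_x$ on $\mathbb R^t$, with any $t$ of these forms independent. Put $f_A=\prod_{x\in A}\ell_x$. For $|B|\le t-1$, choose a point $\xi_B$ at which $\ell_x$ vanishes exactly when $x\in B$. Then
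$$f_A(\xi_B)\ne0\iff A\cap B=\emptyset .$$
The forms of degree $s$ make up a space of dimension $m_s$. We use two observations.

* **(P1)** Suppose pairs $(A_i,B_i)$ of one level satisfy (C1), and an ideal $J$ vanishes at every $\xi_{B_i}$. Then the forms $f_{A_i}$ are linearly independent modulo $J$. Indeed, their evaluation matrix is triangular with nonzero diagonal.

* **(P2)** Suppose $m_k-E$ sets $A$ of size $k$ have independent forms $f_A$, and they all meet a set $S$ of size $t-j$, where $j\ge0$. Then $j=O(E^{1/k})$. Indeed, these forms lie in the ideal $(\ell_x:x\in S)$, whose codimension in degree $k$ is $\binom{j+k-1}{k}$.

For a homogeneous ideal $J$, let $h_s$ be its codimension in degree $s$. We use the real-variable form of Macaulay's theorem (see Björner, Frankl and Stanley [1]): if $h_k=\binom yk$ for a real $y\ge k$, then $h_{k-1}\ge\binom{y-1}{k-1}$.

Put $u=h_{k-1}/m_{k-1}$. The theorem implies
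$$h_k=O\big(h_{k-1}^{\,k/(k-1)}\big)\qquad\text{and}\qquad\frac{h_k}{m_k}\le u-\frac{u(1-u)}k .\tag{2}$$
Both statements are trivial if $h_k=0$. Otherwise $k\le y\le N$, and the first is immediate. For the second, we have $h_k/m_k\le uy/N$ and
$$u\ge\prod_{i=1}^{k-1}\Big(1-\frac{N-y}{N-i}\Big)\ge1-\frac{(k-1)(N-y)}t\ge1-k\Big(1-\frac yN\Big),$$
provided $t\ge(k-1)^2$. Thus $y/N\le1-(1-u)/k$, as required.

### 5.2 A stability lemma

**Lemma 10.** Let $G$ be a family of $m_k-\Delta$ sets of size $k$. Suppose each $p\in G$ has a set $B_p$ of size $t-1$ that avoids $p$ and meets all other members of $G$. Then there is a set $W$ such that
$$|W|=N+O(\Delta/t^{k-1})\qquad\text{and}\qquad\Big|G\,\triangle\,\tbinom Wk\Big|=O(\Delta).$$

*Proof.* Put $\eta=\Delta/m_k$, which is nonnegative by Lemma 4. For a vertex set $Z$, define
$$\rho(Z)=\frac{\#\{p:\ |p\cap Z|=1,\ B_p\cap Z=\emptyset\}}{m_{k-1}},\qquad \sigma(Z)=\frac{\#\{p:\ (p\cup B_p)\cap Z\ne\emptyset\}}{m_k}.$$
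Let $J$ be generated by the forms $f_{p\setminus Z}$ with $p$ counted by $\rho(Z)$. These forms are independent by (P1). Hence $\rho(Z)\le1$ and $h_{k-1}/m_{k-1}=1-\rho(Z)$.

If $p$ is not counted by $\sigma(Z)$, then $J$ vanishes at $\xi_{B_p}$. So (P1) gives $h_k/m_k\ge1-\eta-\sigma(Z)$. By (2),
$$\rho(Z)+\frac{\rho(Z)(1-\rho(Z))}k\le\sigma(Z)+\eta .\tag{3}$$

Write $\rho_z$ and $\sigma_z$ for the values on $\{z\}$. Then $\rho(Z)\le\sum_{z\in Z}\rho_z$ and $\sigma(Z)\le\sum_{z\in Z}\sigma_z$. Double counting gives
$$\sum_z\rho_z=\sum_z\sigma_z=(1-\eta)N .\tag{4}$$
Let $W=\{z:\rho_z\ge1/4\}$, so that $|W|\le4N$. Put $a=\sum_{z\notin W}\rho_z\le N$ and $b=\sum_{z\notin W}\sigma_z$.

Form $Z$ by choosing each vertex outside $W$ independently with probability $\theta=1/(8kN)$. Since $|p\cup B_p|=N$, we have
$$\mathbb E\rho(Z)\ge\theta a(1-\theta)^N\ge\theta a\Big(1-\frac1{8k}\Big).$$
Also,
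$$\mathbb E\big[\rho(Z)^2\big]\le\frac{\theta a}4+\theta^2a^2\le\frac{\theta a}2,\qquad\mathbb E\sigma(Z)\le\theta b .$$
Taking expectations in (3) therefore gives
$$\Big(1+\frac1{4k}\Big)a\le b+8kN\eta .$$
Add to this the inequalities (3) for all singletons $Z\subseteq W$, and cancel using (4). We obtain
$$\frac1{4k}\Big(a+\sum_{z\in W}(1-\rho_z)\Big)\le(8k+4)N\eta .$$
By (4) again, $|W|=N+O(\eta t)$. At most $a\,m_{k-1}=O(\Delta)$ members of $G$ are not contained in $W$. Since $\binom{|W|}k=m_k+O(\Delta)$, the lemma follows. ∎

### 5.3 Completing the proof

Let $H$ be critical and $r$-uniform, with cover number $t$ and $n\ge m_k+N$ vertices. We show that $H=H_{r,t}$.

We use the following operation on certificates, called a *round*. Choose a non-leaf $y\notin U$ and two edges $e,f$ through it. Add the covers $B_e+u$ $(u\in e-y)$ and $B_f+u$ $(u\in f-y)$ by cover steps. Then make a vertex step at $y$ with $\mathcal E=\{e,f\}$. A round supplies one more pair than it has new vertices, and its new vertices lie in at most $2r$ minimum covers.

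**Step 1: $H$ has $O(t^{k-1/k})$ non-leaves.**

Build a certificate with $n-t$ pairs using only cover steps. Let $\mathcal A$ be the family of its sets $A$ of size $k$. By (1), $|\mathcal A|=m_k-O(t^{k-1})$. Let $W_0$ be the set of vertices lying in at least $t$ members of $\mathcal A$. Then $|W_0|=O(t^{k-1})$.

Let $M$ be any minimum cover. If $M$ misses some $A\in\mathcal A$, then by Lemma 6 it contains a vertex that was new in the step producing $A$. There are at most $t$ such steps, and each produced at most $t$ pairs. So $M$ misses at most $t^2$ members of $\mathcal A$. Also, at most $t^2$ members meet $M\setminus W_0$. All other members meet $M\cap W_0$. As $k\ge3$, (P2) gives
$$|M\setminus W_0|=O(t^{1-1/k}).$$

Now build a new certificate. Perform rounds until $U$ contains every non-leaf, and finish with cover steps. If there are $q$ rounds, then (1) gives $n-t+q\le m_k+O(t^{k-1})$, so $q=O(t^{k-1})$. The number of non-leaves is therefore at most
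$$t+|W_0|+O(q\,t^{1-1/k})=O(t^{k-1/k}).$$

**Step 2: removing leaves.**

Delete one leaf from each edge that has one. By Lemma 5(b), the result $H^*$ is critical with cover number $t$. From now on, all covers and witnesses refer to $H^*$.

Let $G$ be the family of edges of $H^*$ of size $k$. Write $|G|=m_k-\Delta$, where $\Delta\ge0$ by Lemma 4. The number $n^*=n-|G|$ of vertices of $H^*$ satisfies
$$n^*-N\ge\Delta .\tag{5}$$

All leaves of $H^*$ lie in edges of $G$. Suppose that $g$ of these edges contain a leaf, and temporarily delete one more leaf from each. Bollobás's inequality [2] states that $\sum_e\binom{|e|+t-1}{|e|}^{-1}\le1$ in a critical hypergraph with cover number $t$. It gives
$$\frac{|G|-g}{m_k}+\frac g{m_{k-1}}\le1,\qquad\text{that is,}\qquad g\Big(\frac Nk-1\Big)\le\Delta .$$
So $H^*$ has $O(\Delta/t)$ leaves. Together with (5) and Step 1, this yields
$$\Delta=O(t^{k-1/k}).\tag{6}$$

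Put $\varepsilon=1/k^2$, and let $W$ be given by Lemma 10. For every minimum cover $M$, the set $M\cap W$ meets the $m_k-O(\Delta)$ members of $G$ inside $W$. By (P2) and (6), $|M\setminus W|=O(t^{1-\varepsilon})$. Also $|W|=t+O(t^{1-\varepsilon})$. Hence any two minimum covers differ in $O(t^{1-\varepsilon})$ vertices. Since $U$ always contains a minimum cover,
$$\text{every round in } H^* \text{ has } O(t^{1-\varepsilon}) \text{ new vertices.}\tag{7}$$

**Step 3: filling the lower levels.**

Choose distinct $x_1,\dots,x_{k-1}\in W$ uniformly at random. For $1\le i\le k-1$, put
$$X_i=\{x_1,\dots,x_i\},\qquad G_i=\{p\in G:p\supseteq X_i\},\qquad\delta_i=m_{k-i}-|G_i| .$$
Lemma 4, applied to the pairs $(p\setminus X_i,B_p)$ with $p\in G_i$, gives $\delta_i\ge0$. Lemma 10 gives
$$\mathbb E|G_i|\ge\binom{|W|-i}{k-i}-O(\Delta/t^i)=m_{k-i}-O(\Delta/t^i).$$
We can therefore fix the $x_i$ so that $\sum_it^i\delta_i=O(\Delta)$. In particular,
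$$\delta:=\sum_i\delta_i=O(\Delta/t).$$
By (6), every $G_i$ is nonempty.

Start a certificate with a minimum cover avoiding $X_{k-1}$, for example $B_p+u$ where $p=X_{k-1}+u\in G_{k-1}$. For $i=k-1,\dots,1$ in turn, do the following.

1. Add all minimum covers avoiding $X_i$, by cover steps.
2. Apply Lemma 7 with $X=X_i$, $y=x_i$ and $\mathcal E=G_i$.

The covers $B_p+x_i$ added in item 2 avoid $x_1,\dots,x_{i-1}$, so the hypotheses of Lemma 7 hold each time. Call the pairs from these $k-1$ vertex steps *special*, and all other pairs *ordinary*. There are $|G_i|$ special pairs of level $k-i$. By (1), this certificate and all its extensions have at most $\delta$ ordinary pairs of level below $k$.

Let $U_0$ be the union of the covers so far. The number of ordinary pairs so far is $|U_0|-t-(k-1)=|U_0|-N$. We now bound those of level $k$.

Just before the last vertex step, all covers in the family avoid $x_1$. So $p-x_1$ is a blocker for every $p\in G_1$. By (C2), the ideal
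$$J=(f_{p-x_1}:p\in G_1)$$
vanishes at $\xi_B$ for each pair $(A,B)$ of level $k$ produced so far. This ideal has $h_{k-1}=\delta_1$. By (P1), (2) and (6), the number of these pairs is at most
$$h_k=O\big(\delta_1^{\,k/(k-1)}\big)=O(t^{1-\varepsilon}\delta).$$
Consequently,
$$|U_0|-N=O(t^{-\varepsilon}\Delta).\tag{8}$$

**Step 4: the final count.**

Continue this certificate with rounds until $U$ contains every non-leaf of $H^*$, and finish with cover steps. If there are $q$ rounds, the number of ordinary pairs is $n^*-N+q$.

Every $p\in G$ is an edge, and hence a blocker. So appending all the pairs $(p,B_p)$ with $p\in G$ preserves (C1). By Lemma 4, the certificate had at most $m_k-|G|=\Delta$ pairs of level $k$ before they were appended. Thus
$$n^*-N+q\le\Delta+\delta ,$$
and (5) gives $q\le\delta=O(\Delta/t)$.

Every vertex of $H^*$ lies in $U_0$, or is new in a round, or is a leaf. By (5), (7) and (8),
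$$\Delta\le n^*-N\le O(t^{-\varepsilon}\Delta)+O(q\,t^{1-\varepsilon})+O(\Delta/t)=O(t^{-\varepsilon}\Delta).$$
For large $t$, this forces $\Delta=0$ and $n^*=N$. So $G$ consists of all $k$-subsets of $V(H^*)$. Since no edge of $H^*$ contains another, $H^*=G$. Therefore $H=G^+=H_{r,t}$. ∎
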